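\documentclass[11pt]{article}

\usepackage{amssymb,latexsym,amsmath}
\usepackage{theorem}

\title{\bf Dirac reduction, symplectic singularities and\\ log Calabi-Yau character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dlog}{d\log}
\newcommand{\git}{/\!\!/}
\newcommand{\SP}[1]{\left\langle #1 \right\rangle}
\newcommand{\Bi}[1]{\left( #1 \right)_{\mathfrak{g}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
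\theorembodyfont{\rm}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newenvironment{proof}{{\sc Proof:}}{{\hspace*{\fill} $\square$\\}}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We study the reduced spaces of complex algebraic moment maps with values in Dirac
manifolds, for reductive groups and without regularity assumptions. We prove that the
normalization of every such space has symplectic singularities. For linear actions this is,
up to normalization, a conjecture of Kaledin, Lehn and Sorger. Comparing the 2-form and the
quasi-Poisson bivector of a group-valued moment map, we then prove that normalized character
varieties admit log Calabi-Yau compactifications, for every connected reductive group, every
genus and all boundary conjugacy classes. Their boundary complexes have the rational homology
of spheres.
\end{abstract}

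\tableofcontents

\section{Introduction}

Three themes meet in this paper. The first is that the various kinds of moment maps can be
seen as maps into Dirac manifolds, and so share one reduction procedure \cite{BC,Xu}. The second
is that a space with a group-valued moment map has two descriptions, by a 2-form \cite{AMM} and
by a bivector field \cite{AKM}, each of which determines the other \cite{BC}. The third is that
complex algebraic geometry has a good notion of singular symplectic space, due to Beauville
\cite{Be}. Our aim is to describe reduced spaces in the two places that the reduction theorem of
Bursztyn and Crainic \cite[Sec.~4.4]{BC} does not reach: at their singular points, and at infinity.

Let a complex reductive group $G$ act on a smooth affine symplectic variety $M$, with moment map
$J:M\to\g^*$, and consider
$$
Y=J^{-1}(0)\git G .
$$
A normal variety has \textbf{symplectic singularities} if its smooth locus carries a symplectic
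form which remains regular on a resolution. Such singularities are rational and Gorenstein, and
they are the ones to which the deformation theory and birational geometry of symplectic varieties
apply. Kaledin, Lehn and Sorger conjectured that, when $M$ is the cotangent bundle of a
representation, the irreducible components of $Y$ have symplectic singularities (see \cite{Te}).

If $\g^*$ is replaced by $G$ with its Cartan-Dirac structure, the basic reduced spaces are the
\textbf{character varieties}
\begin{equation}\label{eq:char}
\mathcal{M}=\Big\{(a_i,b_i,c_j)\in G^{2g}\times \overline{C}_1\times\dots\times\overline{C}_k
\;\Big|\; \prod_{i=1}^g[a_i,b_i]\prod_{j=1}^k c_j=1\Big\}\git G,
\end{equation}
where $C_1,\dots,C_k$ are conjugacy classes. Here there is a second question. Character
varieties are expected to be \textbf{log Calabi-Yau}, that is, to admit a compactification by a
log canonical pair $(\overline{Y},D)$ with $K_{\overline{Y}}+D\sim0$. The combinatorics of their
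boundary is expected to be that of a sphere. These expectations belong to the geometric $P=W$
conjecture \cite{KNPS,Si,MMS}.

We prove that the \textit{normalization} of a reduced space always has symplectic singularities
(Theorem \ref{thm:local}), and that every normalized component of every character variety
\eqref{eq:char} is log Calabi-Yau (Theorem \ref{thm:infinity}). The paper is laid out as follows.

In Section \ref{sec:ham}, we show that regularity of a differential form on a resolution can be
checked before passing to a reductive quotient. We then introduce a class of possibly singular
hamiltonian spaces with Dirac targets. It contains the smooth affine ones, hamiltonian spaces with
symplectic singularities, and closures of conjugacy classes.

In Section \ref{sec:local}, we prove the theorem on singularities. The group is any reductive
group, the moment map need not be flat, and the generic stabilizer is arbitrary. Among the reduced
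spaces covered are all linear symplectic quotients, multiplicative quiver varieties, and tame and
wild character varieties.

In Section \ref{sec:infinity}, we turn to the boundary of a character variety. The two
descriptions of group-valued moment maps give opposite inequalities for the symplectic volume form.
The 2-form shows that its poles are \textit{at most} simple, along every divisor of every
birational model. The quasi-Poisson bivector shows that they are \textit{at least} simple along the
boundary of one natural compactification. Together they give the log Calabi-Yau property. We deduce
that the boundary complex has the rational homology of a sphere of the expected dimension.

Two things are not proved here. We do not show that reduced spaces are normal, which is part of the
conjecture of Kaledin, Lehn and Sorger as stated, and which is false for general symplectic
representations (Example \ref{ex:nonnormal}). Nor do we determine the integral homotopy type of the
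boundary complex.

Symplectic singularities were previously established family by family: for finite quotients
\cite{Be}; for quiver varieties and character varieties of type $A$ \cite{BS1,BS2}; for tori,
$\SL_2$ and 3-large representations \cite{HSS}; for 2-large actions \cite{FL}; and for many
multiplicative quiver varieties \cite{KS} and moduli spaces of Higgs bundles \cite{Nam}. The usual
tools are codimension estimates and Flenner's extension theorem. We use instead a descent argument,
in the spirit of the $h$-differential forms of Huber and J\"order \cite{HJ}. The infinitesimal
analysis that accompanies it follows Sjamaar and Lerman \cite{SL}.

The log Calabi-Yau property was proved by Whang for $G=\SL_2$ and surfaces with boundary \cite{Wh},
and by Mauri, Mazzon and Stevenson for closed surfaces of genus one in type $A$ \cite{MMS}. Our
compactification is of the kind used by Whang. The boundary complex is known to be a homotopy
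sphere in several cases of type $A$ \cite{Si,MMS,Su1}. Its rational homology is also related to the
cohomological $P=W$ conjecture, see \cite{MMS} and, for reductive groups, \cite{Su2}; we make no use
of that conjecture. The idea that the symplectic form of a moduli space of local systems comes from
algebraic $K$-theory is due to Fock and Goncharov \cite{FG}, and the description of fusion by a
central extension is due to \v{S}evera \cite{Sev}.

\smallskip

\noindent\textbf{Notation:} Varieties are defined over $\CC$ and are reduced, but may be reducible.
In particular, fibres and quotients carry their reduced structure. A resolution is a proper
birational map from a smooth variety. We write $\Oo(M)$ for the algebra of regular functions on $M$.
The group $G$ is reductive with Lie algebra $\g$, the vector field generated by $v\in\g$ on a
$G$-variety $M$ is $v_M$, and $\g\cdot p$ is the tangent space to the orbit of $p$. For a field
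$F\supset\CC$, we write $\Omega^p_F$ for $\Omega^p_{F/\CC}$.

\section{Hamiltonian varieties in Dirac geometry}\label{sec:ham}

\subsection{Extendable forms}

A rational differential form on an irreducible variety $Y$ is \textbf{extendable} if its pull-back
to a resolution of $Y$ is regular. This does not depend on the resolution, and it does not
distinguish $Y$ from its normalization.

\begin{lemma}\label{lem:restrict}
Let $\alpha$ be extendable on $Y$, and let $Z\subset Y$ be an irreducible closed subvariety which
meets the smooth locus of $Y$. Then $\alpha|_Z$ is extendable on $Z$.
\end{lemma}

\begin{proof}
Take a resolution of $Y$ which is an isomorphism over the smooth locus. A resolution of the strict
transform of $Z$ is a resolution of $Z$, and $\alpha$ pulls back to a regular form on it.
\end{proof}

\begin{lemma}\label{lem:surj}
Let $f:Z\to Y$ be a surjective morphism of smooth irreducible varieties, and let $\alpha$ be a
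rational form on $Y$. If $f^*\alpha$ is regular, so is $\alpha$.
\end{lemma}

\begin{proof}
Let $E\subset Y$ be a prime divisor. By surjectivity, some component $E'$ of $f^{-1}(E)$ dominates
$E$. Near a general point of $E'$ there are analytic coordinates in which
$$
f(z,y,y')=(w,y)=(z^e,y),\qquad E=\{w=0\},\qquad e\geq1 .
$$
Write $\alpha=\alpha_0+dw\wedge\alpha_1$, where $\alpha_0$ and $\alpha_1$ do not involve $dw$. Then
$$
f^*\alpha=\alpha_0(z^e,y)+e\,z^{e-1}dz\wedge\alpha_1(z^e,y).
$$
A pole of $\alpha_0$ or $\alpha_1$ along $E$ would thus give a pole of $f^*\alpha$. So $\alpha$ is
regular in codimension one, hence everywhere.
\end{proof}

The next result is the key to Section \ref{sec:local}.

\begin{proposition}\label{prop:descent}
Let $q:Z\to Y$ be a dominant morphism of irreducible varieties. Suppose either that $q$ is proper,
or that $Z$ is affine and $q$ is the quotient map $Z\to Z\git K$ for a connected reductive group
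$K$. If $\alpha$ is a rational form on $Y$ and $q^*\alpha$ is extendable, then $\alpha$ is
extendable.
\end{proposition}

\begin{proof}
Let $\widetilde{Y}\to Y$ be a resolution, which is an isomorphism over a dense open set $U$. Let
$Z_1$ be the closure of $q^{-1}(U)$ in $Z\times_Y\widetilde{Y}$. It is irreducible, and
$Z_1\to Z$ is proper and birational.

We claim that the dominant map $Z_1\to\widetilde{Y}$ has closed image. This is clear if $q$ is
proper. In the second case, taking invariants of a reductive group commutes with arbitrary base
change, so $Z\times_Y\widetilde{Y}\to\widetilde{Y}$ is a good quotient by $K$. It therefore maps the
closed invariant set $Z_1$ to a closed set.

Hence $Z_1\to\widetilde{Y}$ is onto. A resolution $\widetilde{Z}$ of $Z_1$ is a resolution of $Z$,
so $\alpha$ pulls back to a regular form on $\widetilde{Z}$. Now apply Lemma \ref{lem:surj} to
$\widetilde{Z}\to\widetilde{Y}$.
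\end{proof}

\subsection{Presymplectic realizations and their singular versions}

By a \textbf{Dirac target} for $G$ we mean a smooth affine $G$-variety $X$, with a closed invariant
3-form $\phi$ and an equivariant linear map $\sigma:\g\to\Omega^1(X)$, such that
$v\mapsto(v_X,\sigma(v))$ identifies $X\times\g$ with a $\phi$-twisted Dirac structure
$L\subset TX\oplus T^*X$. In particular, $L$ is its own orthogonal for the natural symmetric
pairing.

A \textbf{presymplectic realization} of $X$ \cite{BCWZ,BC} is a smooth $G$-variety $S$, with an
invariant 2-form $\omega$ and an equivariant map $J:S\to X$, such that
\begin{equation}\label{eq:real}
i_{v_S}\omega=J^*\sigma(v),\qquad d\omega+J^*\phi=0,\qquad \ker(\omega)\cap\ker(dJ)=0 .
\end{equation}
For $X=\g^*$ with its Lie-Poisson structure, these are the hamiltonian symplectic $G$-varieties.
For $X=G$ with the Cartan-Dirac structure of a nondegenerate invariant form $\Bi{\cdot,\cdot}$,
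they are the quasi-hamiltonian spaces of \cite{AMM}.

\begin{lemma}\label{lem:linear}
Let $J:S\to X$ be a presymplectic realization, $p\in S$ and $x=J(p)$.
\begin{enumerate}
\item[(i)] If $\alpha\in T^*_pS$ vanishes on $\g\cdot p$, there is a unique $u\in\ker(dJ_p)$ with
$i_u\omega=\alpha$.
\item[(ii)] The kernel of the restriction of $\omega$ to $\ker(dJ_p)$ is $\g_x\cdot p$, where $\g_x$
is the isotropy algebra of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $i_u\omega$ vanishes on $\g\cdot p$. By \eqref{eq:real},
$\SP{\sigma(v),dJ(u)}=0$ for all $v$, so $(dJ(u),0)\in L$. Thus $dJ(u)=v_X(x)$ for some $v$ with
$\sigma(v)_x=0$. The vector $u-v_S(p)$ then lies in $\ker(dJ)$, and has the same contraction with
$\omega$ as $u$.

For $u\in\ker(\omega)$, this gives $u=v_S(p)$. So $\ker(\omega)\subset\g\cdot p$, and any $\alpha$
as in (i) can be written as $i_u\omega$. The previous paragraph corrects $u$ to an element of
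$\ker(dJ)$, which is unique by \eqref{eq:real}.

For (ii), the first equation in \eqref{eq:real} shows that $\g_x\cdot p$ lies in the kernel.
Conversely, let $u\in\ker(dJ)$ be in the kernel, so that $i_u\omega=J^*\beta$ for some
$\beta\in T^*_xX$. Then $\beta(v_X)=\omega(u,v_S)=-\SP{\sigma(v),dJ(u)}=0$ for all $v$. Hence
$(0,\beta)\in L$, that is, $\beta=\sigma(v)_x$ with $v\in\g_x$. Then $u-v_S(p)$ lies in
$\ker(\omega)\cap\ker(dJ)=0$.
\end{proof}

By (i), an invariant function $f$ on $S$ has a \textbf{hamiltonian vector field} $\xi_f$, defined by
\begin{equation}\label{eq:hamvf}
dJ(\xi_f)=0,\qquad i_{\xi_f}\omega=df .
\end{equation}
Uniqueness implies that $\xi_f$ is regular and $G$-invariant.

\begin{definition}\label{def:ham}
A \textbf{hamiltonian variety} with target $X$ is an affine $G$-variety $M$, with an equivariant
map $J:M\to X$ and a partition into finitely many smooth, locally closed, $G$-stable
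\textbf{strata} $S$. Each stratum carries a 2-form $\omega_S$ making $J|_S$ a presymplectic
realization, and we require:
\begin{enumerate}
\item[1.] $\omega_S$ is extendable on each irreducible component of the closure $\overline{S}$;
\item[2.] for $f\in\Oo(M)^G$, the vector fields $\xi_f$ on the strata come from a derivation of
$\Oo(M)$, also denoted by $\xi_f$.
\end{enumerate}
\end{definition}

\begin{example}(\textit{Smooth spaces})\label{ex:smooth}

An affine presymplectic realization is a hamiltonian variety with a single stratum.
\end{example}

\begin{example}(\textit{Actions on symplectic singularities})\label{ex:sing}

Let $M$ be an affine variety with symplectic singularities. Kaledin \cite{Ka1} proved that $M$ has
finitely many symplectic leaves, and that the normalizations of their closures again have symplectic
singularities. So any hamiltonian action on $M$ makes it a hamiltonian variety with target $\g^*$.
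The strata are the $G$-saturations of the leaves.
\end{example}

\subsection{Group-valued moment maps}\label{subsec:group}

Let $G$ be connected, and let $X=G$ carry the Cartan-Dirac structure of $\Bi{\cdot,\cdot}$. For a
field $F\supset\CC$ and $a,b\in G(F)$, put
$$
\Psi(a,b)=\tfrac12\Bi{a^{-1}da\wedge db\,b^{-1}}\in\Omega^2_F .
$$
This is a group 2-cocycle, so it defines a central extension $\widehat{G}(F)=G(F)\times\Omega^2_F$
with product
$$
(a,\alpha)(b,\beta)=(ab,\alpha+\beta+\Psi(a,b)).
$$
We write $\hat{a}=(a,0)$; its inverse is $(a^{-1},0)$. An $F$-point of a quasi-hamiltonian space
gives, by pull-back, an element $(J,\omega)\in\widehat{G}(F)$. In these terms the basic
constructions of \cite{AMM} read as follows \cite{Sev}.
\begin{itemize}
\item[-] A conjugacy class $C$ has the inclusion as moment map, and the 2-form
\begin{equation}\label{eq:theta}
\theta_c(v_C,w_C)=\tfrac12\Bi{(\Ad_c-\Ad_{c^{-1}})v,w}.
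\end{equation}
If $c=hc^0h^{-1}$ with $c^0\in C(\CC)$ and $h\in G(F)$, then
$(c,\theta)=\hat{h}\,\hat{c}^0\,\hat{h}^{-1}$.
\item[-] The fused double $G\times G$ has $(J,\omega)=[\hat{a},\hat{b}]$.
\item[-] The fusion product of two spaces has $(J,\omega)=(J_1,\omega_1)(J_2,\omega_2)$.
\end{itemize}

The next lemma is the multiplicative form of Panyushev's result on nilpotent orbits \cite{Pan}.

\begin{lemma}\label{lem:class}
For every conjugacy class $C$, the form $\theta$ is extendable on $\overline{C}$.
\end{lemma}

\begin{proof}
Let $s\exp(e)$ be the Jordan decomposition of an element of $C$. Let $H$ be the identity component
of the centralizer of $s$, and let $\mathfrak{h}=\bigoplus\mathfrak{h}_i$ be the grading defined by
an $\mathfrak{sl}_2$-triple through $e$. Let $P\subset H$ be the parabolic subgroup with Lie algebra
$\mathfrak{h}_{\geq0}$, and put $V=s\exp(\mathfrak{h}_{\geq2})$. The $P$-orbit of $s\exp(e)$ is
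dense in $V$, and the Jacobson-Morozov map $G\times^PV\to\overline{C}$ is proper and onto.

For $c\in V$, the operator $\Ad_c-\Ad_{c^{-1}}$ maps $\mathfrak{h}_{\geq0}$ into
$\mathfrak{h}_{\geq2}$, which is orthogonal to $\mathfrak{h}_{\geq0}$. By \eqref{eq:theta},
$\theta$ vanishes on the dense $P$-orbit. The formula for $(c,\theta)$ shows that the pull-back of
$\theta$ by $(\gamma,c)\mapsto\gamma c\gamma^{-1}$ is
$$
\theta+\Psi(\gamma,c)+\Psi(\gamma c,\gamma^{-1}).
$$
So the pull-back of $\theta$ to $G\times V$ is regular. By Lemma \ref{lem:surj} it is regular on the
smooth variety $G\times^PV$, and Proposition \ref{prop:descent} applies.
\end{proof}

We also need the other description of these spaces. By \cite[Sec.~3.5]{BC}, a presymplectic
realization $(S,\omega,J)$ of the Cartan-Dirac structure determines a quasi-Poisson bivector $\pi$.
For a covector $\alpha$, the vector $\pi^\sharp(\alpha)$ is characterized by two equations,
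\begin{equation}\label{eq:inversion}
dJ(\pi^\sharp\alpha)=-(\rho_S\sigma^\vee)^*\alpha,\qquad
i_{\pi^\sharp\alpha}\,\omega=\alpha-\tfrac14(\rho_S\,\rho^\vee dJ)^*\alpha .
\end{equation}
Here $\rho_S:\g\to TS$ is the action, and $\sigma^\vee:T^*G\to\g$ and $\rho^\vee:TG\to\g$ are the
adjoints of $\sigma$ and of the conjugation action. The construction is pointwise linear algebra, so
it applies to complex varieties. If $f$ is invariant then $\rho_S^*df=0$, and comparison with
\eqref{eq:hamvf} gives
\begin{equation}\label{eq:xipi}
\xi_f=\pi^\sharp(df).
\end{equation}

\begin{example}(\textit{Surfaces with boundary})\label{ex:surface}

Let $M=G^{2g}\times\overline{C}_1\times\dots\times\overline{C}_k$, with $J=\prod[a_i,b_i]\prod c_j$.
It is the union of finitely many strata $S=G^{2g}\times C_1'\times\dots\times C_k'$, where $C_j'$ is
a class in $\overline{C}_j$. Each stratum is a fusion product, with
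\begin{equation}\label{eq:word}
(J,\omega_S)=\prod_{i=1}^g[\hat{a}_i,\hat{b}_i]\;\prod_{j=1}^k\hat{h}_j\,\hat{c}_j^0\,\hat{h}_j^{-1}
\qquad\mbox{for } c_j=h_jc_j^0h_j^{-1}.
\end{equation}
The form $\omega_S$ is the sum of the forms $\theta$ of the $C'_j$ and of a form which is regular on
$G^{2g+k}$. By Lemma \ref{lem:class}, it is extendable.

The bivectors of all the strata are restrictions of one bivector field $\pi$ on $G^{2g+k}$, the
fusion of $g$ doubles and $k$ copies of $G$ \cite[Secs.~3, 5 and 10]{AKM} (see also \cite{ABM}). It
has the form
\begin{equation}\label{eq:quadratic}
\pi=\sum_r \eta_r\wedge\eta_r' ,
\end{equation}
where each $\eta_r$ and $\eta'_r$ is a left- or right-invariant vector field on one factor of
$G^{2g+k}$. By \eqref{eq:xipi}, condition 2.\ of Definition \ref{def:ham} holds. So $M$ is a
hamiltonian variety, and $J^{-1}(1)\git G$ is the character variety \eqref{eq:char}.
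\end{example}

\section{Reduced spaces: the local picture}\label{sec:local}

\subsection{The singularity theorem}

Let $J:M\to X$ be a hamiltonian variety, and let $x\in X$ be a point whose orbit is closed. Its
stabilizer $K=G_x$ is then reductive. We put
$$
Z=J^{-1}(x),\qquad q:Z\longrightarrow Y=Z\git K .
$$
Since $J^{-1}(G\cdot x)=G\times^KZ$ is closed in $M$, the \textbf{reduced space} $Y$ is a closed
subvariety of $M\git G$.

The formula $\{f,f'\}=\xi_f(f')$ defines a skew-symmetric biderivation of $\Oo(M)^G$. Each $\xi_f$
annihilates $J^*\Oo(X)$, so it preserves the ideal generated by the equations of $G\cdot x$. In
characteristic zero, a derivation which preserves an ideal also preserves its minimal primes and its
radical \cite{Sei}. Hence the bracket descends to $\Oo(Y)$. We call a closed subvariety of $Y$ a
\textbf{Poisson subvariety} if its ideal is preserved by all the derivations $\{f,\cdot\}$. The
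irreducible components of $Y$ are examples.

Our first main result is the following.

\begin{theorem}\label{thm:local}
The reduced space $Y$ is a Poisson variety with finitely many symplectic leaves. The normalization
of every irreducible Poisson subvariety of $Y$, and in particular of every irreducible component of
$Y$, has symplectic singularities.
\end{theorem}

The theorem will follow from Proposition \ref{prop:descent} and the next statement, which compares
the bracket on $Y$ with the 2-forms on $M$. We write $K^\circ$ for the identity component of $K$.

\begin{proposition}\label{prop:generic}
Let $Y'\subset Y$ be an irreducible Poisson subvariety. Then the bracket of $Y'$ is nondegenerate at
a general point, and so is inverse to a rational 2-form $\omega'$. Moreover, there are a stratum $S$
and an irreducible, closed, $K^\circ$-stable subvariety $Z'\subset Z\cap\overline{S}$, which meets
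$S$ and dominates $Y'$, such that
\begin{equation}\label{eq:basic}
\omega_S|_{Z'}=q^*\omega' .
\end{equation}
\end{proposition}

We give the proofs in Section \ref{subsec:proofs1}, after some consequences.

\begin{corollary}
The normalization of a reduced space has rational Gorenstein singularities. If $J^{-1}(x)$ is
normal, then $Y$ itself has symplectic singularities.
\end{corollary}

\begin{proof}
Symplectic singularities are rational and Gorenstein \cite{Be}, and quotients of normal varieties
are normal.
\end{proof}

\begin{example}(\textit{Ordinary hamiltonian reduction})

By Example \ref{ex:smooth}, the theorem applies to $J^{-1}(0)\git G$ for every symplectic
representation of every reductive group. By Example \ref{ex:sing}, the class of affine varieties
with symplectic singularities is closed under hamiltonian reduction followed by normalization. The
conclusion is local on $Y$, so it also holds for quotients of semistable loci, which are covered by
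saturated affine open sets.
\end{example}

\begin{example}(\textit{Quasi-hamiltonian reduction})

By Example \ref{ex:surface}, the theorem applies to all the character varieties \eqref{eq:char}.
Multiplicative quiver varieties \cite{VdB} and wild character varieties with semisimple formal
monodromy \cite{Bo} are reductions of smooth affine quasi-hamiltonian spaces at closed conjugacy
classes, so it applies to them as well.
\end{example}

\begin{example}(\textit{Normalization is needed})\label{ex:nonnormal}

Kraft and Procesi \cite{KP} realize closures of nilpotent orbits in orthogonal and symplectic Lie
algebras as quotients $J^{-1}(0)\git G$, for linear actions of products of orthogonal and symplectic
groups. They show that some of these closures are not normal, for instance the one of type $(3,2,2)$
in $\mathfrak{so}_7$.
\end{example}

\subsection{The proofs}\label{subsec:proofs1}

\noindent{\bf Proof of Proposition \ref{prop:generic}:}\\
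We begin by choosing good points above $Y'$. By Luna's slice theorem \cite{Lu}, $Y$ is a finite
union of locally closed sets $Y_{(H)}$, where $y\in Y_{(H)}$ if the closed orbit in $q^{-1}(y)$ has
stabilizer conjugate to the reductive group $H\subset K$. The stabilizer of any point above
$Y_{(H)}$ is conjugate to a subgroup of $H$. Consequently, an $H$-fixed point above $Y_{(H)}$ has
stabilizer exactly $H$, and its orbit is closed.

There are finitely many classes $(H)$ and finitely many strata $S$. So we can choose them in such a
way that some irreducible component $W$ of
$$
Z^H\cap S\cap q^{-1}\big(Y'\cap Y_{(H)}\big)
$$
dominates $Y'$. Let $p$ be a general point of $W$ and $y=q(p)$. The orbit $G\cdot p$ is closed in
$M$, and $G_p=H$. All tangent vectors at $p$ below are taken in $T_pS$.

By Lemma \ref{lem:linear}(ii), the form $\omega_S$ makes $\ker(dJ_p)/\mathfrak{k}\cdot p$ a
symplectic representation of $H$. Since $H$ is reductive, the subspace of invariants
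$$
E=\big(\ker(dJ_p)/\mathfrak{k}\cdot p\big)^H
$$
is symplectic.

\begin{claim}\label{claim:diff}
Every linear form on $E$ is induced by $df_p$ for some $f\in\Oo(M)^G$.
\end{claim}

\begin{proof}
Let $I\subset\Oo(M)$ be the ideal of the closed orbit $G\cdot p$, and let $N$ be the normal bundle of
this orbit in $S$. The equivariant map $I\to\Gamma(G\cdot p,N^*)$, $f\mapsto df$, is onto because
$M$ is affine. Taking invariants, we see that the differentials of invariant functions fill out
$(N_p^*)^H$. Finally, $\ker(dJ_p)\cap\g\cdot p=\mathfrak{k}\cdot p$, so $E$ embeds in $N_p^H$.
\end{proof}

For $f\in\Oo(M)^G$, the vector $\xi_f(p)$ is $H$-invariant and lies in $\ker(dJ_p)$. By
\eqref{eq:hamvf}, its class in $E$ is the symplectic dual of $df|_E$. By the claim, these classes
span $E$, and the natural map from $E$ to the Zariski tangent space $T_y(M\git G)$ is injective. We
use this map to regard $E$ as a subspace. Then $E$ is precisely the span of the values at $y$ of the
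derivations $\{f,\cdot\}$.

Since $Y'$ is a Poisson subvariety, it follows that $E\subset T_yY'$. On the other hand, $W$ is
contained in $Z\cap S^H$, so $T_pW\subset\ker(dJ_p)^H$. Generic smoothness gives
$$
T_yY'=dq(T_pW)\subset E .
$$
Thus $T_yY'=E$. The bracket of $Y'$ is therefore nondegenerate at $y$, and its inverse $\omega'$ is
the symplectic form of $E$. In particular, $\omega_S$ and $q^*\omega'$ agree on $T_pW$.

Let $Z'$ be the closure of $K^\circ\cdot W$. For general $p\in W$ we have
$T_pZ'=T_pW+\mathfrak{k}\cdot p\subset\ker(dJ_p)$. On this space both $\omega_S$ and $q^*\omega'$
have $\mathfrak{k}\cdot p$ in their kernel, so they agree. Both forms are $K^\circ$-invariant, and
\eqref{eq:basic} follows.
\hspace*{\fill}$\square$

\medskip

\noindent{\bf Proof of Theorem \ref{thm:local}:}\\
Let $Y'$, $\omega'$, $S$ and $Z'$ be as in Proposition \ref{prop:generic}. The map $J$ is constant
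on $Z'$, so $\omega_S|_{Z'}$ is closed by \eqref{eq:real}. Hence $\omega'$ is closed. Applied to the
components of $Y$, this shows that the bracket satisfies the Jacobi identity.

The points at which $Y'$ is singular, or at which its bracket is degenerate, form a proper Poisson
subvariety of $Y'$. Its complement in $Y'$ is a single leaf. By noetherian induction, $Y$ has
finitely many leaves.

The form $\omega_S$ is extendable on $\overline{S}$, and $Z'$ meets the smooth open subset $S$ of
$\overline{S}$. By Lemma \ref{lem:restrict} and \eqref{eq:basic}, $q^*\omega'$ is extendable on
$Z'$. Now $Z'\to Y'$ factors as
$$
Z'\longrightarrow Z'\git K^\circ\longrightarrow Y' .
$$
The second map is finite, because $Z'\git K^\circ$ is closed in $Z\git K^\circ$, which is finite
over $Y$. Applying Proposition \ref{prop:descent} to each map in turn, we find that $\omega'$ is
extendable on $Y'$.

In particular, $\omega'$ is regular on the smooth locus of the normalization of $Y'$. The Poisson
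bracket of an integral variety extends to its normalization \cite{Ka2}, so the Poisson bivector is
regular on that locus too. The two tensors are inverse to each other on a dense open set, hence on
the whole smooth locus. So $\omega'$ is an extendable symplectic form there.
\hspace*{\fill}$\square$

\section{Reduced spaces: the picture at infinity}\label{sec:infinity}

\subsection{The compactification theorem}

In this section $G$ is connected, and $\mathcal{M}$ is the character variety \eqref{eq:char}. The
integers $g,k\geq0$ and the classes $C_j$ are arbitrary. We fix a closed embedding $G\subset\SL_N$
with $N\geq5$, and take $\Bi{u,v}=\mathrm{tr}(uv)$. This form is nondegenerate on $\g$, since $G$ is
reductive.

Let $Y'$ be an irreducible component of $\mathcal{M}$, or more generally an irreducible Poisson
subvariety, of dimension $d>0$. Let $Y$ be its normalization. By Theorem \ref{thm:local}, $Y$ has
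symplectic singularities. We write $\omega$ for its symplectic form and
$$
\Omega=\omega^{d/2}
$$
for the volume form. It has neither zeros nor poles on the smooth locus of $Y$.

Recall that a pair $(\overline{Y},D)$, with $\overline{Y}$ normal and $\mathrm{div}(\Omega)=-D$, is
\textbf{log canonical} if the log discrepancy
$$
a(E)=1+\ord_E(\Omega)
$$
is nonnegative for every prime divisor $E$ on every normal birational model of $\overline{Y}$
\cite{KM}. Our second main result is the following.

\begin{theorem}\label{thm:infinity}
The variety $Y$ has a normal projective compactification $\overline{Y}$ such that:
\begin{enumerate}
\item[(i)] the reduced boundary $D=\overline{Y}\setminus Y$ is the support of an effective ample
divisor;
\item[(ii)] $\mathrm{div}(\Omega)=-D$, so that $K_{\overline{Y}}+D\sim0$;
\item[(iii)] the pair $(\overline{Y},D)$ is log canonical.
\end{enumerate}
\end{theorem}

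The theorem is a consequence of two propositions, one for each description of the moment map.

\begin{proposition}\label{prop:upper}
There are a finite extension $F$ of the function field $\CC(Y)$, and elements $s_r,t_r\in F^\times$,
such that
\begin{equation}\label{eq:dlog}
\omega=\sum_r\dlog s_r\wedge\dlog t_r\qquad\mbox{in }\Omega^2_F .
\end{equation}
Consequently, $a(E)\geq0$ for every prime divisor $E$ on every normal birational model of $Y$.
\end{proposition}

\begin{proposition}\label{prop:lower}
There is a normal projective compactification $\overline{Y}$ of $Y$ which satisfies (i), and such
that $a(E)\leq0$ for every component $E$ of $D$.
\end{proposition}

Indeed, together they show that $\Omega$ has a pole of order exactly one along each component of
$D$, which is (ii). Then (iii) is the last assertion of Proposition \ref{prop:upper}. Before proving
the propositions, we describe what the theorem says about the boundary.

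Choose a projective resolution $f:\widetilde{X}\to\overline{Y}$ such that the reduced preimage
$\Delta$ of $D$ has simple normal crossings. The \textbf{boundary complex} $\mathcal{D}(Y)$ is the
dual intersection complex of $\Delta$. Its homotopy type depends only on $Y$, and not on the
compactification or the resolution \cite{Pay}.

\begin{corollary}\label{cor:sphere}
The boundary complex $\mathcal{D}(Y)$ has the rational homology of the sphere $S^{d-1}$.
\end{corollary}

\begin{remark}(\textit{Divisorially log terminal models})

A log canonical pair has a crepant dlt modification, which extracts only divisors with $a(E)=0$
\cite[Thm.~3.1]{KK}. By Theorem \ref{thm:local}, every divisor with center meeting $Y$ has
$a(E)\geq1$. So this modification of $(\overline{Y},D)$ is small over $Y$, and is an isomorphism
over $Y$ when $Y$ is $\QQ$-factorial. In particular, every smooth character variety has a dlt log
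Calabi-Yau compactification. Dual complexes of such pairs are studied in general in \cite{KX}.
\end{remark}

\begin{example}(\textit{Reducible representations})

Take $G=\SL_2$, $g\geq2$ and $k=0$. The singular locus of $\mathcal{M}$ is the Poisson subvariety
$Y=(\CC^\times)^{2g}/\{\pm1\}$, where $-1$ acts by inversion. A toric compactification with a
symmetric fan shows that $\mathcal{D}(Y)$ is the real projective space $\mathbb{RP}^{2g-1}$. So, in
the generality of Corollary \ref{cor:sphere}, rational coefficients cannot be replaced by integral
ones.
\end{example}

\subsection{The proofs}

\noindent{\bf Proof of Proposition \ref{prop:upper}:}\\
Let $S=G^{2g}\times C'_1\times\dots\times C'_k$ and $Z'$ be given by Proposition
\ref{prop:generic}. Since $Z'$ dominates $Y'$, the generic point of $Y$ lifts to an $F$-point
$(a_i,b_i,c_j)$ of $Z'\cap S$, for some finite extension $F$ of $\CC(Y)$. Enlarging $F$, we may
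write $c_j=h_jc_j^0h_j^{-1}$ with $h_j\in G(F)$ and $c_j^0\in G(\CC)$. By \eqref{eq:basic} and
\eqref{eq:word},
\begin{equation}\label{eq:central}
(1,\omega)=\prod_{i=1}^g[\hat{a}_i,\hat{b}_i]\;\prod_{j=1}^k\hat{h}_j\,\hat{c}_j^0\,\hat{h}_j^{-1}.
\end{equation}
Because we use the trace form, $\widehat{G}(F)$ is a subgroup of the central extension
$\Gamma=\SL_N(F)\times\Omega^2_F$ defined by the same cocycle $\Psi$. We read \eqref{eq:central} in
$\Gamma$.

The cocycle vanishes on constant matrices, so $c\mapsto\hat{c}$ is a homomorphism
$\SL_N(\CC)\to\Gamma$. As $\SL_N(\CC)$ is perfect, each $\hat{c}_j^0$ lies in the commutator
subgroup $[\Gamma,\Gamma]$. By \eqref{eq:central}, so does $(1,\omega)$.

We now use the following theorem of Steinberg, see \cite[\S\S5, 8, 9]{Mi}. For a field $F$ and
$N\geq5$, the group $\SL_N(F)$ has a universal central extension $\mathrm{St}_N(F)$. The kernel of
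$\mathrm{St}_N(F)\to\SL_N(F)$ is generated by the symbols $\{s,t\}$, for $s,t\in F^\times$, where
$\{s,t\}$ is the commutator of any lifts of the matrices
$$
A=\mathrm{diag}(s,s^{-1},1,1,\dots,1),\qquad B=\mathrm{diag}(t,1,t^{-1},1,\dots,1).
$$

Universality gives a homomorphism $\mathrm{St}_N(F)\to\Gamma$ over $\SL_N(F)$. Its image and the
center of $\Gamma$ together generate $\Gamma$, so the image contains $[\Gamma,\Gamma]$. Hence
$(1,\omega)$ is the image of a product of symbols and their inverses. The image of $\{s,t\}$ is
$$
[\hat{A},\hat{B}]=\big(1,\Psi(A,B)-\Psi(B,A)\big)=(1,\dlog s\wedge\dlog t).
$$
This proves \eqref{eq:dlog}.

It follows that, over $F$, the form $\Omega$ is a sum of forms
$\dlog f_1\wedge\dots\wedge\dlog f_d$. Such a form has at most a simple pole along any divisor.
Given $E$, let $E'$ be a divisor above it in the normalization of the model in $F$, with
ramification index $e$. Then
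$$
e\,\big(1+\ord_E(\Omega)\big)=1+\ord_{E'}(\Omega)\geq0 ,
$$
so $a(E)\geq0$.
\hspace*{\fill}$\square$

\medskip

\noindent{\bf Proof of Proposition \ref{prop:lower}:}\\
The variety $M$ of Example \ref{ex:surface} is closed in the space of $(2g+k)$-tuples of $N\times N$
matrices. Let $\Oo(M)_{\leq m}$ consist of the restrictions of polynomials of degree at most $m$ in
the matrix entries. This filtration is $G$-stable. Let $A'_{\leq m}$ be the image of
$\Oo(M)^G_{\leq m}$ in $A'=\Oo(Y')$.

Left- and right-invariant vector fields on $G$ act linearly on matrix entries, so they do not raise
degrees. By \eqref{eq:xipi} and \eqref{eq:quadratic},
\begin{equation}\label{eq:filtered}
\{A'_{\leq m},A'_{\leq n}\}\subset A'_{\leq m+n}.
\end{equation}

Consider the Rees algebra
$$
R'=\bigoplus_{m\geq0}A'_{\leq m}\,\tau^m\subset A'[\tau].
$$
It is a quotient of the algebra of $G$-invariants in the Rees algebra of $\Oo(M)$, so it is finitely
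generated. Its normalization $R$ is a finitely generated graded subalgebra of $\Oo(Y)[\tau]$, with
$R_0=\CC$ and $R[\tau^{-1}]=\Oo(Y)[\tau,\tau^{-1}]$. Therefore
$$
\overline{Y}=\mathrm{Proj}(R)
$$
is a normal projective variety in which $Y$ is the open set $\{\tau\neq0\}$. A suitable power of
$\tau$ defines an effective ample divisor with support $D$. This is (i).

Extend the Poisson bracket to $\Oo(Y)[\tau]$ by making $\tau$ a Casimir. By \eqref{eq:filtered},
$R'$ is a Poisson subalgebra. Hence so is its normalization $R$ \cite{Ka2}, and
$\{R_m,R_n\}\subset R_{m+n}$.

A component $E$ of $D$ corresponds to a homogeneous prime $\mathfrak{p}\subset R$ which is minimal
over $(\tau)$. Each derivation $\{r,\cdot\}$, $r\in R$, annihilates $\tau$, and so preserves
$\mathfrak{p}$ \cite{Sei}. The local ring $\Oo_E$ of $\overline{Y}$ along $E$ consists of the
homogeneous fractions of degree zero with denominator outside $\mathfrak{p}$. Denoting its maximal
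ideal by $\mathfrak{m}_E$, we obtain
$$
\{\Oo_E,\Oo_E\}\subset\Oo_E,\qquad\{\Oo_E,\mathfrak{m}_E\}\subset\mathfrak{m}_E .
$$

Thus the Poisson bivector $\pi_Y=\omega^{-1}$ is regular at a general point of $E$ and tangent to
$E$. Its top exterior power then vanishes along $E$, since $\dim(E)<d$. Up to a constant, this power
is the inverse of $\Omega$. Hence $\ord_E(\Omega)\leq-1$.
\hspace*{\fill}$\square$

\medskip

\noindent{\bf Proof of Corollary \ref{cor:sphere}:}\\
Put $\widetilde{Y}=\widetilde{X}\setminus\Delta$, which is a resolution of $Y$. We use the following
facts from mixed Hodge theory \cite{De,Pay}:
$$
\widetilde{H}_{i-1}(\mathcal{D}(Y),\CC)\cong\Gr^W_{2d}H^{2d-i}(\widetilde{Y},\CC),\qquad
F^dH^{2d-i}(\widetilde{Y},\CC)=H^{d-i}(\widetilde{X},K_{\widetilde{X}}+\Delta).
$$
The group $\Gr^W_{2d}$ is the top weight quotient, and is of type $(d,d)$. So the space in the second
formula maps onto the one in the first. In particular, both vanish for $i>d$.

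Let $H$ be an effective ample divisor with support $D$. For small rational $\epsilon>0$, the divisor
$\epsilon f^*H$ is nef and big, and its round-up is $\Delta$. The Kawamata-Viehweg vanishing theorem
\cite{KM} gives $H^j(\widetilde{X},K_{\widetilde{X}}+\Delta)=0$ for $j>0$. This disposes of the case
$i<d$.

Let $i=d$. The form $\Omega$ is regular on $\widetilde{Y}$ by Theorem \ref{thm:local}, and has at
most simple poles along $\Delta$ by Proposition \ref{prop:upper}. So it is a section of
$K_{\widetilde{X}}+\Delta$. Any other section is $u\,\Omega$ for a rational function $u$. Since
$\mathrm{div}(\Omega)=-D$ on $\overline{Y}$, the function $u$ has no poles on the normal projective
variety $\overline{Y}$, and is constant. Hence $F^dH^d(\widetilde{Y},\CC)$ is spanned by the class
of $\Omega$.

It remains to show that this class does not lie in $W_{2d-1}$. Choose a smooth variety $U$ with
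function field $F$, mapping to $\widetilde{Y}$, on which the functions $s_r,t_r$ of \eqref{eq:dlog}
are units. The pull-back of $\Omega$ to $U$ is a nonzero logarithmic $d$-form, so its class is a
nonzero element of $F^dH^d(U,\CC)$. By \eqref{eq:dlog}, this class is $(2\pi i)^d$ times a rational
class, so it also lies in the complex conjugate $\overline{F^d}$. In a mixed Hodge structure,
$F^d\cap\overline{F^d}\cap W_{2d-1}=0$. Thus the class is not in $W_{2d-1}H^d(U,\CC)$. Pull-back
preserves the weight filtration, so the class of $\Omega$ on $\widetilde{Y}$ is not in $W_{2d-1}$
either. Hence $\widetilde{H}_{d-1}(\mathcal{D}(Y),\CC)$ is one-dimensional.
\hspace*{\fill}$\square$

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{ABM} A. Alekseev, H. Bursztyn, E. Meinrenken, Pure spinors on Lie groups,
{\em Ast\'erisque} {\bf 327} (2009).

\bibitem{AKM} A. Alekseev, Y. Kosmann-Schwarzbach, E. Meinrenken, Quasi-Poisson manifolds,
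{\em Canad. J. Math.} {\bf 54} (2002).

\bibitem{AMM} A. Alekseev, A. Malkin, E. Meinrenken, Lie group valued moment maps,
{\em J. Differential Geom.} {\bf 48} (1998).

\bibitem{Be} A. Beauville, Symplectic singularities, {\em Invent. Math.} {\bf 139} (2000).

\bibitem{BS1} G. Bellamy, T. Schedler, Symplectic resolutions of quiver varieties,
{\em Selecta Math.} {\bf 27} (2021).

\bibitem{BS2} G. Bellamy, T. Schedler, Symplectic resolutions of character varieties,
{\em Geom. Topol.} {\bf 27} (2023).

\bibitem{Bo} P. Boalch, Geometry and braiding of Stokes data; fission and wild character varieties,
{\em Ann. of Math.} {\bf 179} (2014).

\bibitem{BC} H. Bursztyn, M. Crainic, Dirac structures, momentum maps and quasi-Poisson manifolds,
in {\em The breadth of symplectic and Poisson geometry}, Progr. Math. {\bf 232}, Birkh\"auser, 2005.

\bibitem{BCWZ} H. Bursztyn, M. Crainic, A. Weinstein, C. Zhu, Integration of twisted Dirac brackets,
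{\em Duke Math. J.} {\bf 123} (2004).

\bibitem{De} P. Deligne, Th\'eorie de Hodge II, {\em Publ. Math. IH\'ES} {\bf 40} (1971).

\bibitem{FG} V. Fock, A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory,
{\em Publ. Math. IH\'ES} {\bf 103} (2006).

\bibitem{FL} B. Fu, J. Liu, Hamiltonian reductions as affine closures of cotangent bundles,
arXiv:2601.03068.

\bibitem{HSS} H.-C. Herbig, G. Schwarz, C. Seaton, Symplectic quotients have symplectic
singularities, {\em Compos. Math.} {\bf 156} (2020).

\bibitem{HJ} A. Huber, C. J\"order, Differential forms in the $h$-topology,
{\em Algebr. Geom.} {\bf 1} (2014).

\bibitem{Ka1} D. Kaledin, Symplectic singularities from the Poisson point of view,
{\em J. Reine Angew. Math.} {\bf 600} (2006).

\bibitem{Ka2} D. Kaledin, Normalization of a Poisson algebra is Poisson,
{\em Proc. Steklov Inst. Math.} {\bf 264} (2009).

\bibitem{KS} D. Kaplan, T. Schedler, Multiplicative preprojective algebras are 2-Calabi-Yau,
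{\em Algebra Number Theory} {\bf 17} (2023).

\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, Harmonic maps to buildings and singular
perturbation theory, {\em Comm. Math. Phys.} {\bf 336} (2015).

\bibitem{KK} J. Koll\'ar, S. Kov\'acs, Log canonical singularities are Du Bois,
{\em J. Amer. Math. Soc.} {\bf 23} (2010).

\bibitem{KM} J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic varieties},
Cambridge Univ. Press, 1998.

\bibitem{KX} J. Koll\'ar, C. Xu, The dual complex of Calabi-Yau pairs,
{\em Invent. Math.} {\bf 205} (2016).

\bibitem{KP} H. Kraft, C. Procesi, On the geometry of conjugacy classes in classical groups,
{\em Comment. Math. Helv.} {\bf 57} (1982).

\bibitem{Lu} D. Luna, Slices \'etales, {\em M\'em. Soc. Math. France} {\bf 33} (1973).

\bibitem{MMS} M. Mauri, E. Mazzon, M. Stevenson, On the geometric $P=W$ conjecture,
{\em Selecta Math.} {\bf 28} (2022).

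\bibitem{Mi} J. Milnor, {\em Introduction to algebraic $K$-theory}, Ann. of Math. Studies {\bf 72},
Princeton Univ. Press, 1971.

\bibitem{Nam} G. Nam, Symplectic resolutions of moduli spaces of $G$-Higgs bundles,
arXiv:2607.24681.

\bibitem{Pan} D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent
orbits, {\em Funct. Anal. Appl.} {\bf 25} (1991).

\bibitem{Pay} S. Payne, Boundary complexes and weight filtrations,
{\em Michigan Math. J.} {\bf 62} (2013).

\bibitem{Sei} A. Seidenberg, Differential ideals in rings of finitely generated type,
{\em Amer. J. Math.} {\bf 89} (1967).

\bibitem{Sev} P. \v{S}evera, Moduli spaces of flat connections and Morita equivalence of quantum
tori, {\em Doc. Math.} {\bf 17} (2012).

\bibitem{Si} C. Simpson, The dual boundary complex of the $\SL_2$ character variety of a punctured
sphere, {\em Ann. Fac. Sci. Toulouse Math.} {\bf 25} (2016).

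\bibitem{SL} R. Sjamaar, E. Lerman, Stratified symplectic spaces and reduction,
{\em Ann. of Math.} {\bf 134} (1991).

\bibitem{Su1} T. Su, Cell decomposition and dual boundary complexes of character varieties,
arXiv:2307.16657.

\bibitem{Su2} T. Su, The $P=W$ conjecture for reductive groups, arXiv:2611.39492.

\bibitem{Te} R. Terpereau, Invariant Hilbert schemes and desingularizations of symplectic reductions
for classical groups, {\em Math. Z.} {\bf 277} (2014).

\bibitem{VdB} M. Van den Bergh, Non-commutative quasi-Hamiltonian spaces,
{\em Contemp. Math.} {\bf 450} (2008).

\bibitem{Wh} J. P. Whang, Global geometry on moduli of local systems for surfaces with boundary,
{\em Compos. Math.} {\bf 156} (2020).

\bibitem{Xu} P. Xu, Momentum maps and Morita equivalence, {\em J. Differential Geom.} {\bf 67} (2004).

\end{thebibliography}
\end{footnotesize}

\end{document}
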